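\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Pic}{\mathrm{Pic}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Universal equivalence over higher-dimensional fields]{Universal equivalence on cubic surfaces and hypersurfaces over higher-dimensional fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The analogue of the weak Mordell--Weil theorem for a smooth cubic surface asserts that its rational points form finitely many classes for Manin's universal equivalence. We show that this fails for a diagonal surface over $\Q(t)$, which answers a question of Kanevsky and Manin. We also give counterexamples over every finitely generated field of characteristic $0$ or $3$ that is neither finite nor global, and in higher dimensions. The proofs rest on a congruence satisfied by collinear points at places of residue characteristic $3$.
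\end{abstract}

\maketitle

\section{Introduction}\label{S-Intro}

In \cite{M68}, \cite{M86} and \cite{M97}, Manin initiated the search for finiteness theorems on cubic hypersurfaces that would extend the Mordell--Weil theorem for plane cubics over finitely generated fields. Let $X \subset \PP^{n+1}$ be a smooth cubic hypersurface of dimension $n \geq 2$ over an infinite field $K$. Recall that points $P, Q, R \in X(K)$ are {\it collinear} if there is a $K$-line that either cuts out the cycle $P + Q + R$ on $X$, or lies on $X$ and contains all three points. An equivalence relation $\sim$ on $X(K)$ is {\it admissible} if for any collinear triples $(P,Q,R)$ and $(P',Q',R')$, the conditions $P \sim P'$ and $Q \sim Q'$ imply $R \sim R'$. The finest admissible relation is called the {\it universal equivalence} and is denoted by $U$.

A choice of base point makes $X(K)/U$ into a commutative Moufang loop of exponent dividing $6$, so this set plays the role of the quotient $E(K)/6E(K)$ for an elliptic curve $E$. It is finite as soon as it is finitely generated. The counterpart of the weak Mordell--Weil theorem is therefore the following question, which Kanevsky and Manin formulate for surfaces in \cite[\S1.4]{KM}.

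\vskip2mm

\noindent {\bf Question.} {\it Let $X$ be a smooth cubic hypersurface of dimension $\geq 2$ over a finitely generated field $K$. Is the set $X(K)/U$ finite?}

\vskip2mm

A positive answer is equivalent to the weakest of the finite generation properties considered in \cite[\S3.4]{KM}. It would also imply the finiteness of $X(K)/R$, because $R$-equivalence is admissible.

Manin \cite[Ch.~II]{M86} proved the finiteness of $X(K)/U$ over local fields, and Swinnerton-Dyer \cite{SD} showed that $U$ is trivial for $p$-adic surfaces with good reduction, apart from some exceptional cases in residue characteristics $2$ and $3$. Further positive results come from secant and tangent constructions. By Siksek \cite{Sik}, a single point generates $X(K)$ when $X$ is a surface containing two skew $K$-lines, and by Papanikolopoulos and Siksek \cite{PS}, the same holds for hypersurfaces of large dimension over $\Q$. In the other direction, Siksek \cite{Sik} found surfaces over $\Q$ that require arbitrarily many generators, and Kanevsky \cite{Kan} found a finite nonassociative loop of classes over $\Q_3(\sqrt{-3})$. Recently, Kanevsky, Salazar and Harvey \cite{KSH} showed that $U$ is strictly finer than $R$ on certain $2$-adic surfaces. All of these constructions yield finitely many classes, and we have not found in the literature a smooth cubic hypersurface of dimension $\geq 2$ over a finitely generated field with $X(K)/U$ infinite.

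Our first result provides such an example.

\begin{thm}\label{T-Diag}
Let $X$ be the cubic surface
\begin{equation}\label{E-Diag}
T_0^3 + 3T_1^3 + 9T_2^3 = T_3^3
\end{equation}
over $K = \Q(t)$. Then $X(K)/U$ is infinite. More precisely, for $u \in \Z[t]$ the point
$$
P(u) = (1 - 12u^3 - 24u^6 : 24u^5 : 2u : 1 + 12u^3 - 24u^6)
$$
lies on $X$, and $P(u)$ and $P(u')$ can be universally equivalent only if $u \equiv u' \pmod 3$. On the other hand, $X$ is $\Q$-rational, and $X(K)/R$ consists of one element.
\end{thm}

Thus, the classes in question are invisible to $R$-equivalence, and hence also to zero-cycles and the Brauer group. For the general statement, we recall that the {\it Kronecker dimension} of a finitely generated field is its transcendence degree over the prime field, increased by one in characteristic zero. It is $\geq 2$ precisely when the field is neither finite nor global.

\begin{thm}\label{T-Main}
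Let $K$ be a finitely generated field of characteristic $0$ or $3$ and of Kronecker dimension $\delta \geq 2$. For every $n$ with $2 \leq n < 3^{\delta}$, there is a smooth cubic hypersurface $X$ of dimension $n$ over $K$ such that the loop $X(K)/U$ maps onto an infinite elementary abelian $3$-group. For $n = 2$, one can take $X$ to be $K$-rational. If $n = 2$ and $\mathrm{char}\, K = 0$, one can instead take $X$ to have Picard rank one.
\end{thm}

In particular, counterexamples exist in every dimension $n \geq 2$. They also exist among minimal surfaces, for which Manin \cite{M97} considered the Mordell--Weil problem to be most natural. Our method does not decide the Question over global fields, or in characteristics other than $0$ and $3$ (see Remark \ref{R-Limits}).

The idea of obtaining admissible relations from congruences goes back to Manin \cite{M86}, and congruences at a prime above $3$ were used by Kanevsky \cite{Kan}. The main point of our argument is an estimate, proved in \S\ref{S-Collinear}, that places no finiteness condition on the residue field: in a suitable affine chart, any three collinear points add up to a vector that is $3$-adically small. In \S\S\ref{S-Surfaces}--\ref{S-FG}, we combine it with explicit rational curves that meet infinitely many residue classes. Finally, in \S\ref{S-Appl} we show that the example in Theorem \ref{T-Diag} is stable under small $3$-adic deformations, and derive lower bounds over number fields.

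\section{Collinear points in residue characteristic three}\label{S-Collinear}

This section contains the local estimate on which all of our examples are based. We first explain how it will be used.

Let $X$ be a smooth cubic hypersurface over $K$, and let $A$ be an $\F_3$-vector space. We call a map $\varphi \colon X(K) \to A$ {\it additive} if
$$
\varphi(P) + \varphi(Q) + \varphi(R) = 0
$$
for every collinear triple $(P,Q,R)$; similar maps are used in \cite{Sik}. We say that $S \subset X(K)$ {\it generates $X(K)$ modulo $U$} if $X(K)$ is the only subset that contains $S$, is a union of $U$-classes, and contains the third point of a collinear triple whenever it contains the first two. This corresponds to the rule $A_{\infty}$ of \cite[\S3.4]{KM}.

\begin{lemma}\label{L-Additive}
Let $\varphi \colon X(K) \to A$ be a surjective additive map.

\vskip1mm

\noindent {\rm (a)} The map $\varphi$ is constant on $U$-classes. For a base point $O$ with $\varphi(O) = 0$, it induces a surjective homomorphism of loops $X(K)/U \to A$.

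\vskip1mm

\noindent {\rm (b)} A set that generates $X(K)$ modulo $U$ has at least $1 + \dim_{\F_3} A$ elements.
\end{lemma}

\begin{proof}
For a collinear triple, $\varphi(P)$ and $\varphi(Q)$ determine $\varphi(R)$. So the fibers of $\varphi$ define an admissible relation, and $U$ refines it. Write $P \circ Q$ for the class of a third point collinear with $P$ and $Q$. The loop operation is $O \circ (P \circ Q)$, and $\varphi$ sends this class to $\varphi(P) + \varphi(Q)$. This proves (a).

In $A$, we have $-\alpha - \beta = 2\alpha - \beta$. Hence the preimage under $\varphi$ of the affine span of $\varphi(S)$ is closed under taking third points. It is a union of $U$-classes by (a), and (b) follows.
\end{proof}

For the rest of the section, $K$ is a field with a nonarchimedean absolute value such that $|3| < 1$; we allow $\mathrm{char}\, K = 3$. To a diagonal form $N = a_1x_1^3 + \cdots + a_mx_m^3$ with $a_i \in K^{\times}$, we attach the ultrametric norm
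$$
\| u \| = \max_i \, |a_i|^{1/3} |u_i|
$$
on $K^m$. We say that $N$ is {\it strongly anisotropic} if $|N(u)| = \|u\|^3$ for all $u \in K^m$. For a polynomial $h = \sum h_I x^I$ and a real number $\rho > 0$, we set
$$
|h|_{\rho} = \max_I \, |h_I| \prod_{i=1}^m \bigl( \rho \, |a_i|^{-1/3} \bigr)^{I_i}.
$$

\begin{prop}\label{P-Sum}
Let $N$ be strongly anisotropic, and let $\rho > 0$ and $|3| \leq \varepsilon < 1$. Suppose that $f = N + \ell + g$, where $\ell$ is a linear form and $g$ is a polynomial of degree $\leq 3$ such that
$$
|\ell|_{\rho} \leq \rho^3 \quad \text{and} \quad |g|_{\rho} \leq \varepsilon \rho^3.
$$
Let $X \subset \PP^m$ be the hypersurface $w^3 f(x/w) = 0$, and identify the $K$-points of the chart $w \neq 0$ with $K^m$. Then

\vskip1mm

\noindent {\rm (a)} every $P \in X(K)$ lies in this chart and satisfies $\|P\| \leq \rho$, and $X$ contains no $K$-lines;

\vskip1mm

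\noindent {\rm (b)} every collinear triple $(P,Q,R)$ satisfies $\| P + Q + R \| \leq \varepsilon \rho$.
\end{prop}

\begin{proof}
By the definition of $|h|_{\rho}$, for a term $h_I x_{i_1} \cdots x_{i_j}$ of $h$ and vectors $u^{(1)}, \dots, u^{(j)} \in K^m$, we have
\begin{equation}\label{E-Mono}
\bigl| h_I \, u^{(1)}_{i_1} \cdots u^{(j)}_{i_j} \bigr| \leq |h|_{\rho} \prod_{k=1}^{j} \frac{\| u^{(k)} \|}{\rho}.
\end{equation}
Let $f_3$ and $g_3$ be the cubic parts of $f$ and $g$. Then (\ref{E-Mono}) gives $|g_3(u)| \leq \varepsilon \|u\|^3$, and therefore
\begin{equation}\label{E-Lead}
|f_3(u)| = \|u\|^3 \quad \text{for all } u \in K^m.
\end{equation}
Thus $X$ has no $K$-points on the hyperplane $w = 0$. Since every $K$-line has a $K$-point on this hyperplane, $X$ contains no $K$-lines. If $P \in K^m$ and $\|P\| > \rho$, then (\ref{E-Mono}) gives
$$
|\ell(P)| \leq \rho^2 \|P\| < \|P\|^3 \quad \text{and} \quad |g(P)| \leq \varepsilon \|P\|^3 < \|P\|^3.
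$$
So $|f(P)| = |N(P)| \neq 0$, which proves (a).

Now let $(P,Q,R)$ be collinear. By (a), the corresponding line does not lie on $X$, and we can parametrize its affine part as $P + su$ with $u \in K^m$, $u \neq 0$. Write
$$
f(P + su) = f_3(u)s^3 + c_2s^2 + c_1s.
$$
Counted with multiplicities, the roots of this polynomial are $0, s_1, s_2$, where $Q = P + s_1u$ and $R = P + s_2u$. Consequently,
\begin{equation}\label{E-Vieta}
P + Q + R = 3P - \frac{c_2}{f_3(u)} \, u.
\end{equation}
The contribution of $N$ to $c_2$ is $3 \sum a_i P_i u_i^2$, which has absolute value at most $|3| \rho \|u\|^2$. The form $\ell$ contributes nothing. By (\ref{E-Mono}) and the bound $\|P\| \leq \rho$, the contribution of $g$ has absolute value at most $\varepsilon \rho \|u\|^2$. Hence $|c_2| \leq \varepsilon \rho \|u\|^2$. In view of (\ref{E-Lead}), both terms on the right of (\ref{E-Vieta}) have norm at most $\varepsilon \rho$.
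\end{proof}

Note that the proof treats tangent lines and secants alike. To apply the proposition, we need a supply of strongly anisotropic forms. From now on, discrete valuations $v$ are normalized to have value group $\Z$. We write $\cO_v$ for the valuation ring, $\kappa$ for the residue field, $\bar{u}$ for the residue of $u \in \cO_v$, and $|\cdot|$ for an associated absolute value.

\begin{lemma}\label{L-Aniso}
Let $v$ be a discrete valuation of $K$ with $\mathrm{char}\, \kappa = 3$, and let $a \in K^{\times}$ satisfy $3 \nmid v(a)$. Suppose that the residues of $b_1, \dots, b_q \in \cO_v^{\times}$ are linearly independent over $\kappa^3$. Then the form
\begin{equation}\label{E-Form}
\sum_{j=1}^{q} b_j \bigl( 2x_j^3 - a y_j^3 - a^2 z_j^3 \bigr)
\end{equation}
is strongly anisotropic, and so is any form obtained from it by omitting variables.
\end{lemma}

\begin{proof}
Put $B(u) = \sum b_j u_j^3$. If $\max |u_j| = 1$, then $B(u)$ has nonzero residue by our assumption. So $|B(u)| = \max |u_j|^3$ for all $u \in K^q$. The form (\ref{E-Form}) equals $2B(x) - aB(y) - a^2B(z)$. The valuations of the nonzero terms in this sum are distinct modulo $3$, so the absolute value of the sum is the largest of their absolute values. The last assertion follows by setting variables equal to zero.
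\end{proof}

\begin{rem}\label{R-Wound}
If $\mathrm{char}\, K = 3$ and $g = 0$, then $f$ is an additive polynomial, the affine part of $X$ is a wound unipotent group, and collinear points add up to exactly zero. Such groups were studied by Oesterl\'e \cite{Oe}, and Koll\'ar \cite{Kol} used hypersurfaces of this kind as examples of cubics that are not unirational. Their projective closures are not smooth. Proposition \ref{P-Sum} shows that a part of the group law survives on nearby smooth hypersurfaces, including those of characteristic zero.
\end{rem}

\section{Surfaces in characteristic zero: Proof of Theorem \ref{T-Diag}}\label{S-Surfaces}

Here we assume that $\mathrm{char}\, K = 0$. We will deduce Theorem \ref{T-Diag} from two statements about the family of surfaces
$$
X_{a,c} \colon \quad 2x^3 + cxw^2 = ay^3 + a^2z^3 \qquad (a, c \in K^{\times}).
$$
Up to nonzero constants, the partial derivatives of the equation are $6x^2 + cw^2$, $y^2$, $z^2$ and $xw$. They have no common zero in $\PP^3$, so $X_{a,c}$ is smooth.

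\begin{prop}\label{P-Surj}
Let $v$ be a discrete valuation of $K$ with $\mathrm{char}\, \kappa = 3$, and suppose that $3 \nmid v(a)$. Then for every $c \in K^{\times}$ there is a surjective additive map $X_{a,c}(K) \to \kappa$.
\end{prop}

\begin{proof}
By Lemma \ref{L-Aniso}, the form $N = 2x^3 - ay^3 - a^2z^3$ is strongly anisotropic. We apply Proposition \ref{P-Sum} with
$$
\ell = cx, \quad g = 0, \quad \rho = |c|^{1/2}, \quad \varepsilon = |3|,
$$
and look at the affine coordinate $z/w$. Put $r = |c|^{1/2} |a|^{-2/3}$. We obtain that $|z/w| \leq r$ at every $K$-point, and that the sum of the values of $z/w$ over a collinear triple has absolute value at most $|3| r$.

Since $3v(c) - 4v(a)$ is prime to $3$, the number $r$ does not belong to $|K^{\times}|$. Choose $\lambda \in K^{\times}$ with $|\lambda|$ as large as possible subject to $|\lambda| < r$. Then the elements of $K$ of absolute value $\leq r$ form the set $\lambda \cO_v$, and those of absolute value $\leq |3| r$ form the set $3\lambda \cO_v$. It follows that
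\begin{equation}\label{E-Phi}
\varphi(x : y : z : w) = \overline{z/(\lambda w)}
\end{equation}
is a well-defined additive map $X_{a,c}(K) \to \kappa$.

For surjectivity, we use the identity
$$
2x^3 + cx \Bigl( 1 - \frac{x^2}{c} \Bigr)^2 = cx + \frac{x^5}{c}.
$$
It shows that for each $s \in K$, the formulas
\begin{equation}\label{E-Curve}
x = \frac{a^2s^3}{c}, \qquad y = \frac{a^3s^5}{c^2}, \qquad z = s, \qquad w = 1 - \frac{x^2}{c}
\end{equation}
define a point $\Gamma(s) \in X_{a,c}(K)$, since $cx = a^2z^3$ and $x^5/c = ay^3$. Take $s = \lambda u$ with $u \in \cO_v$. Then $|x^2/c| = (|s|/r)^6 < 1$, so $w$ has residue $1$. Thus $\varphi(\Gamma(\lambda u)) = \bar{u}$.
\end{proof}

Next, we show that the family contains both rational and minimal surfaces. Part (a) below is a classical fact about diagonal surfaces (cf. \cite{CTKS}); we include the short argument.

\begin{prop}\label{P-Pic}
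{\rm (a)} If $6c$ is a square in $K$, then $X_{a,c}$ is $K$-rational.

\vskip1mm

\noindent {\rm (b)} If $a$ is not a cube in $K$, and neither $6c$ nor $-2c$ is a square in $K$, then $X_{a,c}$ has Picard rank one.
\end{prop}

\begin{proof}
Let $\beta$ be a square root of $c/6$. Over $K(\beta)$, the equation of $X = X_{a,c}$ becomes
\begin{equation}\label{E-Beta}
(x + \beta w)^3 + (x - \beta w)^3 = ay^3 + a^2z^3.
\end{equation}

(a) In this case $\beta \in K$. For each cube root $\alpha$ of $a$, the equations
$$
x + \beta w = \alpha y, \qquad x - \beta w = \alpha^2 z
$$
define a line on $X$. These three lines are pairwise disjoint and are permuted by the Galois group. Contracting them, we obtain a del Pezzo surface of degree $6$ over $K$. It has a $K$-point because $X$ does, and every such surface is $K$-rational (see \cite[Ch.~IV]{M86}).

(b) Let $\omega$ be a primitive cube root of unity, and put $K' = K(\omega) = K(\sqrt{-3})$. By our assumptions, $c/6$ is not a square and $a$ is not a cube in $K'$. So $L = K'(\alpha, \beta)$, where $\alpha^3 = a$, is a cyclic extension of $K'$ of degree $6$. By (\ref{E-Beta}), the substitution
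$$
(S_0, S_1, S_2, S_3) = (x + \beta w, \ x - \beta w, \ -\alpha y, \ -\alpha^2 z)
$$
identifies $X_L$ with the Fermat surface $Y \colon S_0^3 + S_1^3 + S_2^3 + S_3^3 = 0$. The $27$ lines of $Y$ are defined over $K'$ and generate its geometric Picard group. Hence the Galois group of $K'$ acts on the geometric Picard group of $X$ as the group $G = \langle \sigma, \tau \rangle$ of order $6$ acts on that of $Y$. Here $\sigma = \mathrm{diag}(1,1,\omega,\omega^2)$, and $\tau$ interchanges $S_0$ and $S_1$.

We may compute the rank of the $G$-invariants over $\mathbb{C}$. By the Lefschetz fixed point formula, the trace of $\gamma \in G$ on $\Pic(Y_{\mathbb{C}}) = H^2(Y(\mathbb{C}), \Z)$ equals $\chi(Y^{\gamma}) - 2$, where $\chi$ is the Euler characteristic. The identity has trace $7$. Each of $\sigma^{\pm 1}$ fixes exactly the three points of $Y$ with $S_2 = S_3 = 0$, so has trace $1$. The fixed locus of $\tau$ consists of the smooth plane cubic $S_0 = S_1$ and the point $(1:-1:0:0)$, while each of $\sigma^{\pm 1}\tau$ fixes only this point. So these three elements have trace $-1$. The invariants therefore have rank $(7 + 2 - 3)/6 = 1$. Thus $X$ has Picard rank one over $K'$, and hence over $K$.
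\end{proof}

\noindent {\it Proof of Theorem \ref{T-Diag}.} The substitution
\begin{equation}\label{E-Subst}
(T_0, T_1, T_2, T_3) = (w - x, \ y, \ z, \ w + x)
\end{equation}
identifies (\ref{E-Diag}) with $X_{3,6}$. Under it, $P(u)$ corresponds to the point
\begin{equation}\label{E-Gamma}
\Gamma(2u) = (12u^3 : 24u^5 : 2u : 1 - 24u^6)
\end{equation}
of the curve (\ref{E-Curve}). Let $v$ be the Gauss extension to $\Q(t)$ of the $3$-adic valuation, so that $v(3) = 1$ and $\kappa = \F_3(t)$. In the proof of Proposition \ref{P-Surj} we then have $r = |3|^{-1/6}$, and we may take $\lambda = 1$. For $u \in \Z[t]$, the additive map (\ref{E-Phi}) sends $P(u)$ to $2\bar{u}$. The assertions about $U$ now follow from Lemma \ref{L-Additive}(a).

By Proposition \ref{P-Pic}(a), the surface $X$ is $\Q$-rational. In characteristic zero, the set of $R$-equivalence classes is a birational invariant of smooth projective varieties \cite[Proposition 10]{CTS}. So $X(K)/R$ consists of one element. \hfill $\Box$

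\begin{rem}
In Proposition \ref{P-Surj}, every value of $\varphi$ is attained on the rational curve $\Gamma$. Hence, if $\kappa$ is infinite, a single $R$-class splits into infinitely many $U$-classes on the minimal surfaces of the family as well.
\end{rem}

\section{Hypersurfaces over finitely generated fields: Proof of Theorem \ref{T-Main}}\label{S-FG}

We now extend the construction to higher dimensions and to characteristic $3$. In the latter case, the surfaces $X_{a,c}$ are not smooth, and we will use the perturbation term $g$ in Proposition \ref{P-Sum}. Theorem \ref{T-Main} is a consequence of the following statement about valued fields.

\begin{prop}\label{P-General}
Let $K$ be a field with a discrete valuation $v$ such that $\mathrm{char}\, \kappa = 3$, and let $2 \leq n < 3[\kappa : \kappa^3]$. Then there exist a smooth cubic hypersurface $X$ of dimension $n$ over $K$ and a surjective additive map $X(K) \to \kappa$. For $n = 2$, one can take $X$ to be $K$-rational.
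\end{prop}

\begin{proof}
Let $\pi$ be a uniformizer. Choose $b_1 = 1, b_2, \dots, b_q$ as in Lemma \ref{L-Aniso} with $3q \geq n + 1$, and take $a = \pi$. Omitting variables from (\ref{E-Form}), we obtain a strongly anisotropic form
$$
N = 2x^3 - \pi y^3 - \pi^2 z^3 + N'
$$
in $n + 1$ variables, where $N'$ is a diagonal form in the remaining $n - 2$ variables.

\vskip1mm

\noindent {\it Case 1: $\mathrm{char}\, K = 0$.} Let $X$ be given by $N + 6xw^2 = 0$. It is smooth by the computation at the start of \S\ref{S-Surfaces}, and it contains $X_{\pi,6}$ as a linear section. Proposition \ref{P-Sum} applies with $\ell = 6x$, $g = 0$, $\rho = |6|^{1/2}$ and $\varepsilon = |3|$. Exactly as before, (\ref{E-Phi}) defines an additive map on $X(K)$. This map is already surjective on $X_{\pi,6}(K)$. If $n = 2$, then $X = X_{\pi,6}$ is $K$-rational by Proposition \ref{P-Pic}(a).

\vskip1mm

\noindent {\it Case 2: $\mathrm{char}\, K = 3$.} Put $F_0 = N + zw^2$. Let $C \subset \PP^{n+1}$ be the twisted cubic parametrized by
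$$
(x : y : z : w) = (u : u^2 : u^3 : 1 - \pi u^3),
$$
with the other coordinates equal to zero. Since $2 = -1$ and
$$
u^3 + \pi u^6 + \pi^2 u^9 = u^3 (1 - \pi u^3)^2,
$$
the form $F_0$ vanishes on $C$.

We claim that some cubic form $G$ over $K$ vanishes on $C$ and defines a smooth hypersurface. Over an algebraic closure of $K$, a smooth cubic $n$-fold has a smooth surface as a linear section, and hence contains a twisted cubic. Moreover, all twisted cubics in $\PP^{n+1}$ are projectively equivalent. So smoothness is a nonempty Zariski-open condition on the $K$-vector space of cubic forms vanishing on $C$. As $K$ is infinite, the claim follows.

The hypersurface $X \colon F_0 + \mu G = 0$ is then smooth for all but finitely many $\mu \in K$. Put
$$
\ell = z, \quad g = \mu G|_{w = 1}, \quad \rho = |\pi|^{-1/3}, \quad \varepsilon = |\pi|.
$$
We have $|\ell|_{\rho} = \rho |\pi|^{-2/3} = \rho^3$. Choose $\mu$ such that $X$ is smooth and $|\mu|$ is small enough that $|g|_{\rho} \leq \varepsilon \rho^3$. By Proposition \ref{P-Sum}, we have $|x/w| \leq |\pi|^{-1/3}$ on $X(K)$, which means that $x/w \in \cO_v$. Furthermore, the sum of the values of $x/w$ over a collinear triple has absolute value at most $|\pi|^{2/3} < 1$. Hence $\overline{x/w}$ is an additive map $X(K) \to \kappa$. At the point of $C \subset X$ with parameter $u \in \cO_v$ it takes the value $\bar{u}$, so it is surjective.

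Finally, let $n = 2$. The adjunction formula gives $C^2 = 1$. Since $H^1(X, \cO_X) = 0$, the exact sequence
$$
0 \to \cO_X \to \cO_X(C) \to \cO_{\PP^1}(1) \to 0
$$
shows that $\cO_X(C)$ is globally generated and has a three-dimensional space of sections. The resulting $K$-morphism $X \to \PP^2$ has degree $C^2 = 1$, so $X$ is $K$-rational.
\end{proof}

\noindent {\it Proof of Theorem \ref{T-Main}.} The field $K$ is a finite extension of $k_0(t_1, \dots, t_{\delta - 1})$, where $k_0 = \Q$ or $k_0 = \F_3(t_0)$. Take the Gauss extension of the $3$-adic, respectively $t_0$-adic, valuation of $k_0$, and extend it to $K$. We obtain a discrete valuation $v$ whose residue field $\kappa$ is a finite extension of $\F_3(t_1, \dots, t_{\delta - 1})$. Thus $[\kappa : \kappa^3] = 3^{\delta - 1}$, and $\kappa$ is infinite because $\delta \geq 2$. Proposition \ref{P-General} and Lemma \ref{L-Additive}(a) now give all assertions except the last one.

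Suppose that $\mathrm{char}\, K = 0$. The algebraic closure $k$ of $\Q$ in $K$ is a number field. Let $c \geq 5$ be a prime that is unramified in $k$, and let $\pi$ be a uniformizer for $v$. Then neither $6c$ nor $-2c$ is a square in $K$, and $\pi$ is not a cube. By Propositions \ref{P-Surj} and \ref{P-Pic}(b), the surface $X_{\pi,c}$ has the required properties. \hfill $\Box$

\section{Deformations and applications}\label{S-Appl}

The surfaces $X_{a,c}$ are all geometrically isomorphic to the Fermat surface. We begin this section by showing that the failure of finiteness does not depend on this special geometry: after a finite extension of the constant field, it occurs on a whole $3$-adic neighborhood of (\ref{E-Diag}).

\begin{thm}\label{T-Open}
There is an integer $e \geq 1$ with the following property. Let $F$ be a cubic form with integer coefficients such that
$$
F \equiv T_0^3 + 3T_1^3 + 9T_2^3 - T_3^3 \pmod{3^e}.
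$$
Then the surface $X \colon F = 0$ is smooth, and there is a number field $k$ such that $X(k(t))/U$ is infinite.
\end{thm}

\begin{proof}
After the substitution (\ref{E-Subst}) and a change of sign, we may assume that $F$ is congruent modulo $3^e$ to
$$
F_0 = 2x^3 + 6xw^2 - 3y^3 - 9z^3.
$$
The surface $X_0 \colon F_0 = 0$ is smooth, so $X$ is smooth when $e$ is large.

We first deform the curve (\ref{E-Gamma}). Regard it as a quadruple $\gamma_0$ of binary sextic forms without a common zero, defining a morphism $\gamma_0 \colon \PP^1 \to X_0$. The differential of $\gamma_0$ vanishes nowhere. Indeed, $x/z = 6u^2$ has nonzero derivative for $u \neq 0, \infty$, while $z/w$ and $y/w$ are local parameters at $0$ and $\infty$, respectively. Since $\gamma_0^* T_{X_0}$ has degree $6$, it is an extension of $\cO(4)$ by $\cO(2)$.

The partial derivatives of $F_0$ define a surjection $\cO(6)^{\oplus 4} \to \cO(18)$ on $\PP^1$. By the Euler sequence, its kernel $M$ is an extension of $\gamma_0^* T_{X_0}$ by $\cO$. So $H^1(\PP^1, M) = 0$, and the map
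$$
H^0(\PP^1, \cO(6))^{\oplus 4} \to H^0(\PP^1, \cO(18))
$$
is surjective. In other words, the condition $F_0(\gamma) = 0$, viewed as a system of $19$ equations in the $28$ coefficients of $\gamma$, has Jacobian matrix of rank $19$ at $\gamma_0$.

Choose an invertible $19 \times 19$ submatrix, and keep the other nine coefficients equal to those of $\gamma_0$. For large $e$, Hensel's lemma yields a solution $\gamma$ of $F(\gamma) = 0$ with coefficients in $\Z_3$ such that $\gamma \equiv \gamma_0 \pmod 3$ and the chosen submatrix is still invertible at $\gamma$. A nonsingular solution of $19$ equations in $19$ unknowns with rational coefficients is algebraic. So the coefficients of $\gamma$ lie in a number field $k \subset \Q_3$.

Equip $K = k(t)$ with the Gauss extension $v$ of the valuation induced from $\Q_3$. Then $v(3) = 1$ and $\kappa = \F_3(t)$. Put
$$
N = 2x^3 - 3y^3 - 9z^3, \quad \ell = 6x, \quad g = (F - F_0)|_{w=1}, \quad \rho = |3|^{1/2}, \quad \varepsilon = |3|.
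$$
Each of the numbers $\rho |a_i|^{-1/3}$ is at most $|3|^{-1/6}$, so $|g|_{\rho} \leq |3|^{e - 1/2}$. This is at most $\varepsilon \rho^3$ once $e \geq 3$. As in the proof of Theorem \ref{T-Diag}, Proposition \ref{P-Sum} now shows that $\overline{z/w}$ is an additive map $X(K) \to \kappa$. Its value at $\gamma(u)$, for $u \in \cO_v$, is $2\bar{u}$. So it is surjective, and we conclude by Lemma \ref{L-Additive}(a).
\end{proof}

Our next statement concerns number fields. Siksek's lower bounds \cite{Sik} are obtained by varying the surface over $\Q$. Here the surface is fixed and rational, and the bounds grow with the degree of the field.

\begin{cor}\label{C-NF}
Let $X$ be the surface {\rm (\ref{E-Diag})}, and let $k$ be a number field of degree $d$ in which $3$ is unramified. Then $X(k)/U$ has at least $3^d$ elements, and a set that generates $X(k)$ modulo $U$ has at least $d + 1$ elements. In particular, $U$ is strictly finer than $R$ already on $X(\Q)$.
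\end{cor}

\begin{proof}
For each prime of $k$ above $3$, formula (\ref{E-Phi}) with $\lambda = 1$ gives an additive map from $X(k)$ to the residue field. Together, these define an additive map $X(k) \to \cO_k/3\cO_k \simeq \F_3^d$, where $\cO_k$ is the ring of integers of $k$. It sends $P(u)$ to the class of $2u$ for every $u \in \cO_k$, so it is surjective. It remains to apply Lemma \ref{L-Additive}, and to recall that $R$ is trivial because $X$ is $\Q$-rational.
\end{proof}

Kanevsky and Manin \cite[\S3.4]{KM} introduce increasingly permissive rules $A_0, A_1, \dots, A_{\infty}$ for generating points, of which $A_0$ is the usual secant and tangent process. In \cite[Question 3.4.3(1)]{KM}, they ask for which fields and surfaces finitely many points suffice under one of these rules. The surjective additive maps constructed above, combined with Lemma \ref{L-Additive}(b), give

\begin{cor}\label{C-Gen}
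Let $X$ and $K$ be as in Theorem \ref{T-Diag}, or as constructed in the proof of Theorem \ref{T-Main}. Then no finite set generates $X(K)$ modulo $U$. Consequently, $X(K)$ is not finitely generated under any of the rules $A_i$, $0 \leq i \leq \infty$.
\end{cor}

\begin{rem}\label{R-Limits}
Our additive maps extend to the points over the completion $K_v$. By Manin's finiteness theorem over local fields, no such map can detect infinitely many classes when $K$ is a global field. Moreover, the hypothesis $|3| < 1$ is essential in Proposition \ref{P-Sum}, and fields of characteristic other than $0$ and $3$ have no absolute value satisfying it. The Question for these two classes of fields is not settled by the results of this paper.
\end{rem}

\end{document}
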